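\documentclass[10pt]{amsart}
\usepackage{a4wide,amssymb,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dd}{\partial}
\newcommand{\HH}{\mathcal H}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\UU}{\mathcal U}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}

\newtheorem{Theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{Ex}{Example}

\begin{document}

\title[Closed minimal hypersurfaces in contact sub-Riemannian manifolds]
{Closed minimal hypersurfaces in contact sub-Riemannian manifolds\\ and their characteristic curves in the $(2,3)$ case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every closed contact sub-Riemannian $3$-manifold, and every closed strictly pseudoconvex pseudohermitian manifold of any dimension, contains a closed hypersurface which is critical for the horizontal area. As in Almgren's Riemannian theorem, the hypersurface is a stationary integral varifold. It has finite Riemannian area, its characteristic set is negligible, and it satisfies a lower area bound at every point of its support. All min-max widths of the horizontal area are attained in this way. The result follows from a compactness theorem for minimal hypersurfaces of bounded index in Riemannian metrics degenerating to the sub-Riemannian one. In dimension $3$ the surfaces obtained are ruled almost everywhere by horizontal geodesics.
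\end{abstract}

\section*{Introduction}

Every closed Riemannian manifold contains a closed minimal hypersurface. Almgren \cite{Alm} constructed it by a min-max procedure as a stationary integral varifold, and the regularity theory was supplied by Pitts \cite{Pitts} and Schoen--Simon \cite{SS}. In this paper we prove the counterpart of Almgren's theorem for the horizontal area in contact manifolds.

Minimal surfaces of general pseudohermitian and sub-Riemannian manifolds were studied by Cheng, Hwang, Malchiodi and Yang \cite{CHMY} and by Shcherbakova \cite{Sh}, who describe their local structure in dimension $3$. Closed examples are known in manifolds with symmetries, such as the sphere (\cite{CHMY}, \cite{HR}). The general existence theorems known to us come from minimization: they concern the Plateau problem for graphs (\cite{Pau}, \cite{CHY}) and the isoperimetric problem (\cite{GR}). On a sphere with an arbitrary contact sub-Riemannian structure, minimizing the area among closed surfaces gives the empty set, so one has to look for a saddle point. Min-max theory has been extended to anisotropic area functionals (\cite{DD}, \cite{DDL}), but under a uniform ellipticity assumption which the horizontal area does not satisfy.

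Let $M$ be a closed manifold of dimension $2n+1$, $n\ge1$, with a contact form $\theta$ and a Euclidean structure on $\Delta=\ker\theta$. We assume that the two are {\it compatible}, i.e., that the skew-symmetric operator representing $d\theta$ on $\Delta$ is orthogonal. This holds in all strictly pseudoconvex pseudohermitian manifolds. For $n=1$ it is only a normalization of $\theta$.

Even area-minimizing surfaces in the Heisenberg group can fail to be $C^2$ (\cite{CHY}, \cite{Rit}), so a weak notion of solution is needed. By a {\it closed minimal hypersurface} we mean a non-trivial $2n$-rectifiable set with integer multiplicity and finite Riemannian area, which is almost nowhere tangent to $\Delta$ and whose horizontal area is stationary under the flows of {\it all} smooth vector fields (Definition \ref{defmin}). Below, $B(q,r)$ denotes a sub-Riemannian ball.

\begin{Theorem}\label{T1}
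The manifold $M$ contains a closed minimal hypersurface. More precisely, for every $\ell\ge1$ there is one whose horizontal area equals the $\ell$-th min-max width of the horizontal area. Its horizontal area measure $\sigma_0$ satisfies, for some $c,r_0>0$,
\begin{equation}\label{low0}
\sigma_0(B(q,r))\ge c\,r^{2n+1}\qquad\text{for all } q\in\spt\sigma_0,\ r\le r_0 .
\end{equation}
\end{Theorem}

By (\ref{low0}), the compact set $\spt\sigma_0$ has finite $(2n+1)$-dimensional Hausdorff measure for the sub-Riemannian distance, and it differs from the rectifiable set by a null set.

Let $T$ be the Reeb field, and let $g_\eps$ be the Riemannian extension of the metric in which $\eps T$ is a unit normal to $\Delta$. We write $\sigma_\eps$ for $\eps$ times the $g_\eps$-area. On a fixed hypersurface $\sigma_\eps$ tends to $\sigma_0$. This approximation is a standard tool for graphs (\cite{Pau}, \cite{CHY}, \cite{CCM}). For closed hypersurfaces there are two difficulties. First, a bound on $\sigma_\eps$ does not control the nearly horizontal part of a hypersurface, and this part enters the first variation with a large weight. Second, the curvature of $g_\eps$ blows up, and no general sub-Riemannian monotonicity formula is available (see \cite{DGN}, \cite{GPV}), so the area could spread out in the limit. We show that a bound on the Morse index removes both difficulties. The term {\it $\eps$-minimal} refers to $g_\eps$ and is made precise in Section \ref{riem}.

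\begin{Theorem}\label{T2}
For every integer $I\ge0$ there are $c,C,r_0>0$ such that each closed $\eps$-minimal hypersurface $\Sigma\subset M$ of index at most $I$, with $0<\eps\le r_0$, has the following properties:\\
a) its $g_1$-area is at most $C\sigma_\eps(M)$;\\
b) $\sigma_\eps(B(q,r))\ge c\,r^{2n+1}$ for all $q\in\Sigma$ and $\eps\le r\le r_0$.\\
Moreover,\\
c) any sequence of such hypersurfaces with $\eps\to0$ and $\sigma_\eps(M)$ bounded has a subsequence along which $\sigma_\eps$ converges to the horizontal area measure of a closed minimal hypersurface, and the supports converge in the Hausdorff distance.
\end{Theorem}

The key observation is that the second variation of $\sigma_\eps$ along a {\it contact} flow is bounded independently of $\eps$. We take $2n+1$ contact vector fields and insert the length of the vector of their normal components into the stability inequality. The resulting curvature estimate makes the nearly horizontal part uniformly small. The limit then satisfies a conservation law in the Reeb direction as well as in the horizontal ones. This leads to rectifiability and integrality, and integrality in turn gives the lower area bound.

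In the $(2,3)$ case, i.e., for $n=1$, smooth minimal surfaces are swept out by the projections of the integral curves of a vector field $V$ on the horizontal circle bundle \cite{Sh}. We call these projections {\it horizontal geodesics}. Our surfaces retain this structure.

\begin{Theorem}\label{T3}
Let $n=1$ and let $\Sigma$ be the support of a minimal surface given by Theorem \ref{T1} or Theorem \ref{T2}c). Then $\sigma_0$-almost every point of $\Sigma$ is an interior point of a horizontal geodesic arc contained in $\Sigma$.
\end{Theorem}

We do not prove smoothness of these hypersurfaces, and we do not claim that different values of $\ell$ give different supports.

Several of our tools have predecessors. Contact variations of surfaces in the Heisenberg group were studied in \cite{Golo}. Testing stability with the length of a vector of Jacobi fields is a familiar device, see \cite{SZ}. The generating function in Proposition \ref{decay} is in the spirit of those used for Legendrian surfaces in \cite{SW} and \cite{Riv}. The proof of integrality follows Allard \cite{All}; see also \cite{DDG} and \cite{DR}.

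\section{Horizontal area and its Riemannian approximations}

\subsection{Contact structures and their local models}\label{models}

By compatibility, $\Delta$ has local orthonormal frames $X_1,\dots,X_{2n}$ such that
$$
\theta([X_i,X_k])=\Omega_{ik},\qquad
\Omega=\begin{pmatrix}0&\Id\\-\Id&0\end{pmatrix}.
$$
We use only such frames. We identify a horizontal vector with the column of its components and put $\nabla f=(X_1f,\dots,X_{2n}f)$. The brackets $[T,X_i]$ are horizontal. The volume form $\vol$ of $g_1$ is a constant multiple of $\theta\wedge(d\theta)^n$, and $\dv$ denotes the divergence with respect to it.

Every $p\in M$ is the origin of Darboux coordinates $(z,t)$, $z=(x,y)\in\R^{2n}$, in which $\theta=dt+\frac12\sum(y_idx_i-x_idy_i)$, $T=\dd_t$, $\vol$ is the Lebesgue measure, and
$$
X_i=\sum_k a_{ik}\hat X_k,\quad a(0)=\Id,\qquad
\hat X_i=\dd_{x_i}-\frac{y_i}2\dd_t,\quad \hat X_{n+i}=\dd_{y_i}+\frac{x_i}2\dd_t .
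$$
The size of the chart and the derivatives of $a$ are controlled uniformly in $p$. Indeed, all these charts can be obtained from a finite atlas by Heisenberg translations and linear symplectic maps.

To {\it rescale at $(p,r)$} means to pass to the coordinates $(z/r,t/r^2)$, the frame $rX_i$ and the form $\theta/r^2$. The result is a structure of the same type with matrix $a(rz,r^2t)$, and $B(p,sr)$ becomes a ball $B_s$ of radius $s$. We fix a small $r_0<1$ such that for $r\le2r_0$ all rescaled structures are close to the Heisenberg one on $B_{10}$. They form a bounded family in $C^\infty$. Unless stated otherwise, the constants $c$, $C$ and those implicit in $O(\cdot)$ do not depend on $p$, $r$, $\eps$ or the hypersurface.

\subsection{Closed minimal hypersurfaces}

Let $R$ be a countably $2n$-rectifiable set with a positive multiplicity $m$, integrable with respect to the Hausdorff measure $\HH^{2n}$ of $g_1$. For $0\le\eps\le1$ and a covector $\xi$ put
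$|\xi|_\eps^2=\sum\xi(X_i)^2+\eps^2\xi(T)^2$.
If $\xi^1$ is the $g_1$-unit conormal of $R$, we set
$$
\sigma_\eps=m\,|\xi^1|_\eps\,\HH^{2n}|_R .
$$
For $\eps>0$ this is $\eps$ times the $g_\eps$-area. For $\eps=0$ it is the {\it horizontal area}, which agrees up to a constant factor with that of \cite{CHMY} and \cite{Sh}. The points where $|\xi^1|_0=0$ are called {\it characteristic}.

From now on the conormal $\xi$ is normalized by $|\xi|_\eps=1$; for $\eps=0$ we assume that almost no point is characteristic. Put
$$
\nu_i=\xi(X_i),\qquad \alpha=\xi(T),\qquad N=\nu+\eps^2\alpha T .
$$
Then $N$ is the unit normal, and
\begin{equation}\label{unit}
\xi(N)=|\nu|^2+\eps^2\alpha^2=1,\qquad m\,\HH^{2n}|_R=\sqrt{|\nu|^2+\alpha^2}\;\sigma_\eps .
\end{equation}
For any vector $Y$ we have $m\,|i_Y\vol|=|\xi(Y)|\,\sigma_\eps$ on $R$.

If $\phi_s$ is the flow of a vector field $U$, the area of $\phi_s(R)$ equals
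\begin{equation}\label{moved}
\int {\rm Jac}\,\phi_s\,\Big(\sum_i\xi(\phi_s^*X_i)^2+\eps^2\xi(\phi_s^*T)^2\Big)^{1/2}d\sigma_\eps .
\end{equation}
Its derivative at $s=0$ is $\int\dv_\Sigma U\,d\sigma_\eps$, where
\begin{equation}\label{first}
\dv_\Sigma U=\dv U+\sum_i\nu_i\,\xi([U,X_i])+\eps^2\alpha\,\xi([U,T]).
\end{equation}
For $\eps>0$ this is the usual tangential divergence. For $\eps=0$ the differentiation is justified because $\alpha\in L^1(\sigma_0)$ by (\ref{unit}). If $v$ is a constant vector in Darboux coordinates and $h$ is a function, then
\begin{equation}\label{stress}
\dv_\Sigma(hv)=dh(Sv)+O\big((1+|\alpha|)|h||v|\big),\qquad Sv=v-\xi(v)N .
\end{equation}

\begin{defi}\label{defmin}
A closed minimal hypersurface is a pair $(R,m)$ as above such that $m$ is integer-valued, $0<\int_Rm\,d\HH^{2n}<\infty$, $\HH^{2n}$-almost no point of $R$ is characteristic, and
$\int\dv_\Sigma U\,d\sigma_0=0$ for every smooth vector field $U$ on $M$.
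\end{defi}

\noindent{\bf Remark.} On a smooth non-characteristic piece, $\dv_\Sigma(h\nu)=h\dv\nu$. So there the definition gives $\dv\nu=0$, which is the minimal surface equation $d\,i_\nu\vol=0$ of \cite{Sh}.

\subsection{Riemannian minimal hypersurfaces}\label{riem}

For $\eps>0$, an {\it $\eps$-minimal hypersurface} is a non-zero $g_\eps$-stationary integral $2n$-varifold whose support $\Sigma$ is smooth and embedded outside a closed set of zero $\HH^{2n-2}$-measure. Its multiplicity is locally constant on the regular part. Index and stability refer to normal variations with compact support in the regular part. Rescaling at $(p,r)$ keeps $\nu$ and replaces $\eps$, $\alpha$, $\sigma_\eps$ by $\eps/r$, $r\alpha$, $r^{-2n-1}\sigma_\eps$. Rescaling with $r=\eps\le r_0$ and using the Riemannian monotonicity formula, we get
\begin{equation}\label{small}
\sigma_\eps(B(q,\eps))\ge c\,\eps^{2n+1},\qquad q\in\Sigma .
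\end{equation}

We recall why the singular set is harmless. Its complement in a coordinate ball is simply connected, so the regular part is two-sided there. The second variation is
$$
\QQ(\psi)=\int|\nabla^\Sigma\psi|^2-\big(|A|^2+{\rm Ric}(N,N)\big)\psi^2\,d\sigma_\eps ,
$$
where $A$ is the second fundamental form and all quantities refer to $g_\eps$. The singular set has zero $2$-capacity in $\Sigma$. Hence, in a ball where $\Sigma$ is stable, $|A|\in L^2_{loc}$, and $\QQ\ge0$ on bounded $W^{1,2}$ functions with compact support in the ball. Also $\int\dv_\Sigma Y\,d\sigma_\eps=0$ for every compactly supported tangent field $Y\in L^2$ which is smooth on the regular part and has integrable divergence. The second derivative at $s=0$ of the integrand in (\ref{moved}) differs from the integrand of $\QQ(\xi(U))$ by the divergence of a tangent field bounded by $C_{\eps,U}(1+|A|)$. So, for $U$ supported in such a ball, the second derivative of (\ref{moved}) equals $\QQ(\xi(U))$, as in the smooth case.

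\subsection{Results used in the proofs}

The width $\omega_\ell(g)$ is the infimum, over the $\ell$-sweepouts of $M$ by mod $2$ cycles of codimension one, of the supremum of the $g$-area of the cycles in the sweepout \cite{MN}. We may restrict to sweepouts of bounded area, and this class does not depend on $g$. The {\it $\ell$-th width of the horizontal area}, $\omega_\ell^\Delta$, is defined by using the horizontal area on the same class.

\vspace{5pt}
\noindent{\bf (A)} (\cite{MN} and \cite{IMN} in dimensions $3$ to $7$, \cite{Li} in all dimensions $\ge3$.) For every $\eps>0$ and $\ell\ge1$ there is a closed $\eps$-minimal hypersurface of index at most $\ell$ whose $g_\eps$-area, counted with multiplicity, is $\omega_\ell(g_\eps)$.

\vspace{5pt}
\noindent{\bf (B)} (Smirnov \cite{Sm}.) A compactly supported vector measure $Y$ in Euclidean space whose divergence is a measure is a superposition of rectifiable curves without cancellation. In particular, for $|Y|$-a.e. $q$ there is a Lipschitz curve $\gamma:(-\delta,\delta)\to\spt Y$ with $\gamma(0)=q$ such that $\dot\gamma=\frac{dY}{d|Y|}(\gamma)$ at $0$ and almost everywhere.

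\vspace{5pt}
\noindent{\bf (C)} (Arroyo-Rabasa, De Philippis, Hirsch and Rindler \cite[Section 3]{ADHR}.) Let ${\bf S}$ be a square matrix of measures in Euclidean space. Suppose that the divergence of each column is a measure and that $\frac{d{\bf S}}{d|{\bf S}|}$ has rank at least $k$ almost everywhere. Then the restriction of $|{\bf S}|$ to the set where its upper $k$-dimensional density is positive has the form $\varrho\,\HH^k|_R$, with $R$ countably $k$-rectifiable.

\vspace{5pt}
\noindent{\bf (D)} (Allard's strong constancy lemma \cite{All}; see also \cite{DDG}.) Let $F_l\ge0$ be bounded in $L^1(\R^k)$, $k\ge2$, and let $DF_l=\dv E_l+b_l$. Here $E_l$ are matrix measures with mass tending to zero, $b_l$ are vector measures with bounded mass, and all supports lie in a fixed ball. Then $(F_l)$ is precompact in $L^1$.

\vspace{5pt}
We recall the short proof of (D). After a sufficiently fine mollification all the data are smooth. The functions $G_l=\triangle^{-1}\dv b_l$, where $\triangle$ is the Laplacian, are precompact in $L^1_{loc}$. The functions $F_l-G_l=\triangle^{-1}\dv\dv E_l$ tend to zero as distributions, and also in measure by the weak $(1,1)$ inequality. Their negative parts are bounded by $|G_l|$, so these tend to zero in $L^1_{loc}$. Hence $F_l-G_l\to0$ in $L^1_{loc}$.

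\section{Contact variations and uniform estimates}

For a smooth function $f$, the field
$$
U_f=fT+\Omega\nabla f
$$
satisfies $\theta([X_i,U_f])=X_if+(\Omega^2\nabla f)_i=0$. It is the contact vector field with generating function $f$. It depends only on $f$ and $\theta$, and $\dv U_f=(n+1)Tf$.

\subsection{Decay of the area in small balls}

The first estimate does not use stability. Its exponent is smaller than $2n+1$, but we only need it to exceed $1$.

\begin{proposition}\label{decay}
If $r_0$ is small enough, then every closed $\eps$-minimal hypersurface $\Sigma$ with $\eps\le r_0$ has the following properties:\\
a) $\sigma_\eps(B(p,r))\le Cr^{3/2}\sigma_\eps(M)$ for all $p\in M$ and $r\ge\eps$;\\
b) if $p\in\Sigma$, then $\Sigma$ meets every sphere with center $p$ and radius at most $r_0$.
\end{proposition}

\noindent{\bf Proof.} We use Darboux coordinates at $p$. Let $\hat\nabla$ be the gradient with respect to the frame $\hat X_i$, and write $\hat X_i\hat X_kf=(H_f)_{ik}+\frac12\Omega_{ik}Tf$ with $H_f$ symmetric. With $u=\Omega\hat\nabla f$ we have
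$$
[U_f,\hat X_i]=-\sum_k(\hat X_iu_k)\hat X_k,\qquad [U_f,T]=-(Tf)T-\sum_k(Tu_k)\hat X_k .
$$
Substituting into (\ref{first}) and using (\ref{unit}) and $a(0)=\Id$, we obtain
\begin{equation}\label{cont}
\begin{split}
\dv_\Sigma U_f={}&\Big(n+\frac{|\nu|^2}2\Big)Tf+H_f(\nu,\Omega\nu)\\
&+O\Big(|f|+|\hat\nabla f|+(|z|+|t|)|\hat\nabla^2f|+\eps|\hat\nabla Tf|\Big).
\end{split}
\end{equation}
For $f=t$ the right-hand side is positive in a fixed neighborhood of $p$. So no non-zero stationary varifold has compact support in that neighborhood. This proves b).

For a), let $0<s\le1$ and put
$$
\zeta=s^2+\frac{|z|^2}4-it,\qquad \rho=|\zeta|^{1/2},\qquad \beta=\arg\zeta\in\Big(-\frac\pi2,\frac\pi2\Big),\qquad f=-4\,{\rm Im}\,\zeta^{1/4}.
$$
Then $Tf=\rho^{-3/2}\cos\frac{3\beta}4\ge\frac13\rho^{-3/2}$. We have $H_\zeta=\frac12\Id$, so $H_\zeta(\nu,\Omega\nu)=0$. Also $|\hat\nabla\zeta\cdot v|\le\frac12|z||v|$ for real $v$, and $\frac14|z|^2\le\rho^2\cos\beta$. Therefore
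$$
|H_f(\nu,\Omega\nu)|\le\tfrac34|\nu|^2\rho^{-3/2}\cos\beta\le\tfrac34|\nu|^2\,Tf .
$$
The horizontal derivatives of $f$ of order $k\le3$ are $O(\rho^{1/2-k})$. Thus (\ref{cont}) gives
$$
\dv_\Sigma U_f\ge\rho^{-3/2}\big(\tfrac14-C_1\rho-C_1\eps/\rho\big).
$$
Take $s=8C_1r$; if this exceeds $1$, the claim is trivial. Since $\rho\ge s$, we get $\dv_\Sigma U_f\ge\frac1{16}\rho^{-3/2}-C$. Now multiply $f$ by a fixed cut-off function equal to $1$ near $p$ and use stationarity. It follows that the integral of $\rho^{-3/2}$ over a fixed neighborhood of $p$ is at most $C\sigma_\eps(M)$. Since $\rho\le Cr$ on $B(p,r)$, this proves a). $\square$

\subsection{The curvature estimate for stable hypersurfaces}

The horizontal field $\eta=\Omega\nu$ is tangent to $\Sigma$ and has length $|\nu|$. For $n=1$ and $\eps=0$ it is the characteristic vector field of \cite{Sh}. We write a tangent vector as $e=e_H+e_0\,\eps T$ with $e_H$ horizontal.

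\begin{proposition}\label{curv}
Let $\Sigma$ be $\eps$-minimal and stable in the ball $B_1$ of a rescaled structure, with $\eps\le1$. There is a function $\kappa\ge1$ with $\int_{B_{1/2}}\kappa^2d\sigma_\eps\le C\sigma_\eps(B_1)$ such that, on the regular part of $\Sigma\cap B_{1/2}$ and for every $g_\eps$-unit tangent vector $e$,
\begin{align}
e(\alpha)&=-\alpha^2\,\eta\cdot e_H+O\big((1+|\alpha|)\kappa\big),\label{da}\\
e(\nu)&=-\alpha(\eta\cdot e_H)\,\nu-\alpha\,\Omega e_H+O(\kappa),\label{dn}\\
\dv_\Sigma\eta&=(2n-|\nu|^2)\,\alpha+O(\kappa).\label{de}
\end{align}
\end{proposition}

\noindent{\bf Proof.} Let $\chi$ be a cut-off function supported in $B_1$ and equal to $1$ on $B_{1/2}$. Put $f_0=\chi$ and $f_k=\chi z_k$ for $1\le k\le2n$, and let
$$
\psi_k=\xi(U_{f_k})=f_k\,\alpha-\Omega\nu\cdot\nabla f_k,\qquad \Psi=(\psi_0,\dots,\psi_{2n}).
$$
For the flow of $U_{f_k}$ the fields $\phi_s^*X_i$ are horizontal, and $\eps\phi_s^*T$ is a combination of $\eps T$ and the $\eps X_i$. All the coefficients are independent of $\eps$. So the square root in (\ref{moved}) is the length of $L_s(\nu,\eps\alpha)$, where $L_s$ is a matrix with $L_0=\Id$ and with two $s$-derivatives bounded uniformly in $\eps$. Since $(\nu,\eps\alpha)$ is a unit vector, we conclude that
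$$
\QQ(\psi_k)\le C\sigma_\eps(B_1).
$$
Stability gives $\QQ(|\Psi|)\ge0$. In the difference $\sum\QQ(\psi_k)-\QQ(|\Psi|)$ the curvature terms cancel, so
$$
\int|\nabla^\Sigma\Psi|^2-\big|\nabla^\Sigma|\Psi|\big|^2\,d\sigma_\eps\le C\sigma_\eps(B_1).
$$
The integrand is non-negative. We define $\kappa^2$ to be this integrand plus $1$.

On $B_{1/2}$ the vectors $(f_k,\nabla f_k)$ form a basis of $\R^{2n+1}$ whose matrix has bounded inverse. In particular $\Psi\ne0$ there. Put $w=e(\log|\Psi|)$. Then
$$
\sum_k\big(e(\psi_k)-w\psi_k\big)^2=|e(\Psi)|^2-\big(e(|\Psi|)\big)^2\le\kappa^2 .
$$
Since $e(f_k)=e_H\cdot\nabla f_k+\eps e_0Tf_k$ and $\eps|\alpha|\le1$, differentiation gives
$$
e(\psi_k)-w\psi_k=f_k\,b_0-\nabla f_k\cdot\Omega b+O(1),
$$
where
$$
b_0=e(\alpha)-w\alpha,\qquad b=e(\nu)-w\nu+\alpha\,\Omega e_H .
$$
Hence $b_0$ and $b$ are $O(\kappa)$. Differentiating $|\nu|^2+\eps^2\alpha^2=1$, we find
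$$
\nu\cdot b+\eps^2\alpha\,b_0=-w-\alpha\,\eta\cdot e_H .
$$
So $w=-\alpha\,\eta\cdot e_H+O(\kappa)$, and (\ref{da}) and (\ref{dn}) follow.

By (\ref{first}), $\dv_\Sigma X_i=\alpha\eta_i+O(1)$. When $e$ runs over an orthonormal tangent basis, $\sum e_H\otimes e_H=\Id-\nu\otimes\nu$. Using (\ref{dn}) we obtain
$$
\dv_\Sigma\eta=\sum_e\Omega\,e(\nu)\cdot e_H+\alpha|\nu|^2+O(1)
=-\alpha|\nu|^2+\alpha(2n-|\nu|^2)+\alpha|\nu|^2+O(\kappa),
$$
which is (\ref{de}). $\square$

\subsection{The nearly horizontal part}

The hypersurface is nearly horizontal where $|\alpha|$ is large. By (\ref{unit}), the next estimate bounds the $g_1$-area of this region.

\begin{proposition}\label{equi}
Under the assumptions of Proposition \ref{curv}, for every $\lambda\ge1$
$$
\int_{B_{1/4}\cap\{|\alpha|>\lambda\}}|\alpha|\,d\sigma_\eps\le C\lambda^{-1/2}\sigma_\eps(B_1).
$$
\end{proposition}

\noindent{\bf Proof.} Put $D=\sqrt{\lambda^2+\alpha^2}$. By (\ref{da}) and (\ref{de}),
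$$
\dv_\Sigma\Big(\frac\alpha D\,\eta\Big)=(2n-|\nu|^2)\frac{\alpha^2}D-|\nu|^2\frac{\lambda^2\alpha^2}{D^3}
+O\Big(\frac{1+|\alpha|}D\,\kappa\Big).
$$
Since $2n-|\nu|^2\ge1\ge|\nu|^2$, the first two terms add up to at least $\alpha^4/D^3$. This is non-negative, and it exceeds $|\alpha|/3$ where $|\alpha|>\lambda$. Integrate against a cut-off function $\chi\ge0$ supported in $B_{1/2}$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
\int_{\{|\alpha|>\lambda\}}\chi|\alpha|\,d\sigma_\eps\le
C\,\sigma_\eps(B_1)^{1/2}\Big(\int_{\spt\chi}\frac{(1+|\alpha|)^2}{D^2}\,d\sigma_\eps\Big)^{1/2}.
\end{equation}
With $\lambda=1$ we get $\int_{B_{1/3}}|\alpha|\,d\sigma_\eps\le C\sigma_\eps(B_1)$. For general $\lambda$, the last integrand in (\ref{cs}) is at most $2(1+|\alpha|)/\lambda$. It remains to apply (\ref{cs}) with $\chi$ supported in $B_{1/3}$ and equal to $1$ on $B_{1/4}$. $\square$

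\begin{Ex}{\rm
In the Heisenberg group with $n=1$, the surface $t=xy/2$ is minimal for every $g_\eps$. Here $\alpha=(y^2+\eps^2)^{-1/2}$ is a positive Jacobi field, so the surface is stable, and $\sigma_\eps=(y^2+\eps^2)^{1/2}dx\,dy$. Near the characteristic line $y=0$ the integral of $\alpha^2$ grows like $\log(1/\eps)$. Thus Proposition \ref{equi} cannot be strengthened to a uniform $L^2$ bound.
}\end{Ex}

\section{Limits of Riemannian minimal hypersurfaces}

\subsection{Rectifiability and integrality}

We will use the next proposition twice: first with $c_j\to\infty$ to prove the lower area bound, and then with $c_j=1$.

\begin{proposition}\label{limit}
Let $\UU\subset\R^{2n+1}$ be a bounded open set with a sequence of structures as in Section \ref{models}, whose frames converge in $C^\infty$. Let $\Sigma_j$ be $\eps_j$-minimal in $\UU$ for the $j$-th structure, with $\eps_j\to0$. Let $c_j\ge1$, and suppose that the measures $\mu_j=c_j\sigma_{\eps_j}$ have bounded mass and converge weakly in $\UU$ to $\mu\ne0$. Assume that\\
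(i) $\sup_j\int_{\{|\alpha|>\lambda\}}|\alpha|\,d\mu_j\to0$ as $\lambda\to\infty$;\\
(ii) $\mu(B(q,r))\ge c\,r^{2n+1}$ whenever $q\in\spt\mu$, $r\le r_0$ and $B(q,r)\Subset\UU$.\\
Then $c_j$ does not tend to infinity. If $c_j=1$ for all $j$, then $\mu$ is the horizontal area measure of a pair $(R,m)$ satisfying Definition \ref{defmin} for vector fields with compact support in $\UU$.
\end{proposition}

\noindent{\bf Proof.} {\it Step 1: the limit equation.} Push $\mu_j$ forward by $q\mapsto(q,\nu,\alpha)$, giving equal weight to the two signs of the conormal. A subsequence converges to a measure $\Lambda$, which we disintegrate into probability measures $\Lambda_q$ over $\mu$. By (i) we can pass to the limit in integrals of continuous functions which have compact support in $q$ and at most linear growth in $\alpha$. Moreover $\alpha\in L^1(\Lambda)$.

Since $1-|\nu|^2\le\eps_j|\alpha|$, we have $|\nu|=1$ $\Lambda$-almost everywhere. The last term of (\ref{first}) is $O(\eps_j(1+|\alpha|))$. So for every compactly supported $U$
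\begin{equation}\label{limeq}
\int\Big(\dv U+\sum_i\nu_i\,\xi([U,X_i])\Big)\,d\Lambda=0 .
\end{equation}
Define $\bar S(q)v=\int(v-\xi(v)\nu)\,d\Lambda_q$. By (\ref{stress}) and (\ref{limeq}), each column of $\bar S\mu$ has a measure as its divergence.

In the frame $X_1,\dots,X_{2n},T$ the matrix $\bar S$ is block triangular, with diagonal blocks $\Id-\int\nu\otimes\nu\,d\Lambda_q$ and $1$. The matrix $\int\nu\otimes\nu\,d\Lambda_q$ is non-negative and has trace $1$. Hence $\bar S$ has rank at least $2n$, and the rank equals $2n$ only if $\nu=\pm\bar\nu(q)$ $\Lambda_q$-almost everywhere for some unit vector $\bar\nu(q)$. In that case choose the sign of $\xi$ so that $\nu=\bar\nu$, and let $\bar\xi$ be the $\Lambda_q$-mean of $\xi$. Then
\begin{equation}\label{mean}
\bar Sv=v-\bar\xi(v)\bar\nu,\qquad \bar\xi(X_i)=\bar\nu_i .
\end{equation}

\vspace{5pt}
{\it Step 2: rectifiability.} Apply (B) to $(\bar ST)\mu$ multiplied by non-negative cut-off functions. Since $\theta(\bar ST)=1$, for $\mu$-a.e. $q$ there is a Lipschitz curve $\gamma$ in $\spt\mu$ with $\gamma(0)=q$ and, after a linear change of parameter, $\theta(\dot\gamma(0))=1$. Fix such a point; constants may now depend on it.

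Let $h$ be the affine function with $h(q)=0$ and $dh=\theta_q$. For small $r$, $h$ takes all values in $[0,r/2]$ on $\gamma([0,r])$. Since $|\nabla h(p)|\le C|p-q|$, the oscillation of $h$ on each ball $B(\gamma(s),r)$, $0\le s\le r$, is at most $Cr^2$. So at least $c/r$ of these balls are pairwise disjoint. They lie in the Euclidean ball of radius $Cr$ about $q$, which by (ii) has $\mu$-measure at least $c\,r^{2n}$.

Thus $\mu$ has positive Euclidean $2n$-dimensional density almost everywhere. Applying (C), again after localization, we find that $\mu$ is a $2n$-rectifiable measure carried by a set $R$. Let $q$ be a Lebesgue point of $\bar S$ at which $\mu$ has an approximate tangent plane $P$. Blowing up shows that $\bar S(q)v\,\HH^{2n}|_P$ is divergence-free for every $v$, at almost every such $q$. So the image of $\bar S(q)$ lies in $P$. Therefore the rank is $2n$, formula (\ref{mean}) holds, and $P=\ker\bar\xi(q)$.

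In particular $P\ne\Delta_q$, and $\mu$ is the horizontal area measure of $R$ with some real multiplicity $m>0$. The $g_1$-area of $(R,m)$ is finite because $\bar\xi(T)\in L^1(\mu)$. Once $\nu=\bar\nu$ is fixed, the integrand in (\ref{limeq}) is affine in $\xi$. So (\ref{limeq}) says exactly that $(R,m)$ is stationary.

\vspace{5pt}
{\it Step 3: the multiplicity.} Choose $q$ as above which is also a Lebesgue point of $\bar\nu$ and of $\int|\alpha|\,d\Lambda_q$. Regard $\nu_0=\bar\nu(q)$ as a constant vector. Write points of $\R^{2n+1}$ as $q+u+s\nu_0$ with $u\in P$, and let $\pi$ be the projection to $u$. The horizontal area element of $P$ at $q$ is $du=|i_{\nu_0}\vol|$.

Take $r_l\to0$. Let $\tilde\mu_l$ be the image of $r_l^{-2n}\mu_{j(l)}$ under the Euclidean homothety of ratio $1/r_l$ about $q$. At each point choose the sign of $N$ for which it is closer to $\nu_0$. If $j(l)\to\infty$ fast enough, then on bounded sets
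\begin{equation}\label{diag}
\tilde\mu_l\to m(q)\,du|_P,\qquad \int|\alpha|\,d\tilde\mu_l=O(1),\qquad
\int(1+|\alpha|)\,|N-\nu_0|\,d\tilde\mu_l\to0 .
\end{equation}
Here we used (i), the Lebesgue point conditions, and $|N-\nu|\le\eps_j$.

Let $\chi\ge0$ be a cut-off function equal to $1$ for $|u|,|s|\le1$. By the area formula, the image of $\chi\,|\xi(\nu_0)|\,\tilde\mu_l$ under $\pi$ is $F_l\,du$. Here $F_l(u)$ is $c_{j(l)}$ times the sum of the values of $\chi$ at the points of the dilated hypersurface lying over $u$, counted with multiplicity.

Test stationarity with the field $\chi\,h(u)\,v$, where $v\in P$ and $h$ is smooth. By (\ref{stress}) and (\ref{diag}),
$$
\Big|\int\chi\,dh(\pi Sv)\,d\tilde\mu_l\Big|\le C|v|\sup|h| .
$$
Since $\pi\nu_0=0$ and $\xi(N)=1$, we also have
$$
\big|\pi Sv-|\xi(\nu_0)|\,v\big|\le C(1+|\alpha|)\,|N-\nu_0|\,|v| .
$$
These two inequalities and (\ref{diag}) are the hypotheses of (D). Hence $F_l\to m(q)$ in $L^1(\{|u|<1\})$.

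The points with $|s|>1$ contribute $o(1)$ to $F_l$ in $L^1$. The contribution of the remaining points over $\{|u|<1\}$ takes values in $c_{j(l)}\mathbb Z$. So the positive constant $m(q)$ is an $L^1$-limit of functions with values in $c_{j(l)}\mathbb Z$. This is impossible if $c_j\to\infty$, and it makes $m(q)$ an integer if $c_j=1$. $\square$

\subsection{The lower area bound}

\begin{proposition}\label{lower}
Let $\Sigma$ be $\eps$-minimal and stable in $B(q,r)$, where $q\in\Sigma$ and $\eps\le r\le r_0$. Then $\sigma_\eps(B(q,r))\ge c\,r^{2n+1}$.
\end{proposition}

\noindent{\bf Proof.} Otherwise there are $\Sigma_j,\eps_j,q_j,r_j$ for which the ratio $\sigma_{\eps_j}(B(q_j,r_j))/r_j^{2n+1}$ tends to zero. Consider all balls $B(q,r)$ with $q\in\Sigma_j$, $r\ge\eps_j$ and $\dist(q,q_j)+r\le r_j$. By (\ref{small}) the infimum of their ratios is positive for each $j$. Replace $B(q_j,r_j)$ by one of them whose ratio $\vartheta_j$ is at most twice the infimum. Then $\vartheta_j\to0$, and (\ref{small}) shows that $\eps_j/r_j\to0$.

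Rescale at $(q_j,r_j)$ and put $c_j=1/\vartheta_j$. The normalized measures satisfy $\mu_j(B_1)=1$ and
$$
\mu_j(B(q,s))\ge\tfrac12s^{2n+1}\qquad\text{for } q\in\Sigma_j\cap B_{1/2},\quad \eps_j/r_j\le s\le\tfrac12 .
$$
Along a subsequence the structures and the measures converge. Let $\UU$ be a fixed neighborhood of the origin contained in all the balls $B_{1/4}$. By the last inequality, the limit measure is non-zero in $\UU$ and satisfies (ii). Condition (i) follows from Proposition \ref{equi}, multiplied by $c_j$. Since $c_j\to\infty$, this contradicts Proposition \ref{limit}. $\square$

\subsection{Hypersurfaces of bounded index and min-max}

\noindent{\bf Proof of Theorem \ref{T2}.} In this proof constants may depend on $I$.

Consider the balls in which $\Sigma$ is unstable and whose radii are of the form $2^k\eps\le2r_0$, $k\ge0$. Choose one of smallest radius, then one of smallest radius among those disjoint from it, and so on. The process stops after at most $I$ steps. Let $Z$ be the set of chosen centers. Every unstable ball of the family meets a chosen ball of no larger radius. Rounding radii up, we conclude that
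\begin{equation}\label{stab}
\Sigma\text{ is stable in }B(q,r)\quad\text{if}\quad \eps\le r\le r_0\ \text{ and }\ \dist(q,Z)\ge4r .
\end{equation}

We claim that
\begin{equation}\label{glob}
\int_{\{|\alpha|>\lambda\}}|\alpha|\,d\sigma_\eps\le C\lambda^{-1/4}\sigma_\eps(M),\qquad\lambda\ge1 .
\end{equation}
For a ball as in (\ref{stab}), Propositions \ref{equi} and \ref{decay} give
$$
\int_{B(q,r/4)\cap\{|\alpha|>\lambda\}}|\alpha|\,d\sigma_\eps
\le \frac Cr\min\{1,(\lambda r)^{-1/2}\}\,r^{3/2}\sigma_\eps(M)\le C\,r^{1/4}\lambda^{-1/4}\sigma_\eps(M).
$$
For $r=2^k\eps\le r_0$, the set $\{4r\le\dist(\cdot,Z)<8r\}$ is covered by a bounded number of such balls $B(q,r/4)$. For the largest of these radii the same is true of $\{\dist(\cdot,Z)\ge4r\}$. The sum of $r^{1/4}$ over these radii is bounded. There remains the set $\{\dist(\cdot,Z)<4\eps\}$. Since $|\alpha|\le1/\eps$, it contributes only when $\lambda<1/\eps$, and then by Proposition \ref{decay} it contributes at most $C\eps^{1/2}\sigma_\eps(M)\le C\lambda^{-1/4}\sigma_\eps(M)$. This proves (\ref{glob}). Part a) follows from (\ref{glob}) and (\ref{unit}).

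Let $q\in\Sigma$ and $\eps\le r\le r_0$. Choose $s\in(0,r/2)$ which differs from each $\dist(q,p)$, $p\in Z$, by at least $r/(8I+8)$. By Proposition \ref{decay}b) there is $q'\in\Sigma$ with $\dist(q,q')=s$. Put $r'=r/(32I+32)$. If $r'\ge\eps$, then $\Sigma$ is stable in $B(q',r')\subset B(q,r)$ by (\ref{stab}), and Proposition \ref{lower} applies. If $r'<\eps$, we use (\ref{small}) instead. This proves b).

For c), pass to a subsequence along which $\sigma_\eps$ converges to a measure $\mu$. By b), $\mu\ne0$, the supports converge to $\spt\mu$, and $\mu$ satisfies (\ref{low0}). By (\ref{glob}), Proposition \ref{limit} applies with $c_j=1$ in every Darboux chart. A partition of unity gives stationarity for all vector fields on $M$. $\square$

\vspace{5pt}
\noindent{\bf Proof of Theorem \ref{T1}.} On every rectifiable hypersurface $\sigma_0\le\sigma_\eps\le\sigma_0+\eps\sigma_1$. Applying this to sweepouts of bounded area, we get
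$$
\lim_{\eps\to0}\eps\,\omega_\ell(g_\eps)=\omega_\ell^\Delta<\infty .
$$
By (A) there are closed $\eps$-minimal hypersurfaces of index at most $\ell$ with $\sigma_\eps(M)=\eps\,\omega_\ell(g_\eps)$. By Theorem \ref{T2}, a sequence of them converges to a closed minimal hypersurface satisfying (\ref{low0}). Since $M$ is compact, its horizontal area is $\omega_\ell^\Delta$. $\square$

\section{Characteristic curves in the $(2,3)$ case}

Let $n=1$. We parametrize the horizontal circle bundle by the angle $\vp$ of the vector $\cos\vp\,X_1+\sin\vp\,X_2$. The generalized characteristic vector field of \cite{Sh} can be written as
$$
V=\cos\vp\,X_1+\sin\vp\,X_2+(\cos\vp\,\dv X_2-\sin\vp\,\dv X_1)\,\dd_\vp .
$$
We lift the approximating surfaces to this bundle by the direction of $\eta$.

\vspace{5pt}
\noindent{\bf Proof of Theorem \ref{T3}.} Along a subsequence, the sets $Z$ in (\ref{stab}) converge to a finite set, which is $\sigma_0$-null. Around any other point the approximating surfaces are stable in a fixed ball. In a smaller fixed ball $B$ they satisfy (\ref{da})--(\ref{de}), with $\kappa$ bounded in $L^2(\sigma_\eps)$ and $\alpha$ bounded in $L^1(\sigma_\eps)$. Constants may depend on $B$.

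Where $\nu\ne0$, write $\eta=|\nu|(\cos\vp,\sin\vp)$, so that $\nu=|\nu|(-\sin\vp,\cos\vp)$. Take the orthonormal tangent basis $e=\eta/|\nu|$, $e'$. The horizontal part $e'_H$ is parallel to $\nu$ and has length $\eps|\alpha|$. Hence (\ref{da}) and (\ref{dn}) give
$$
e'(\alpha)=O\big((1+|\alpha|)\kappa\big),\qquad e'(\nu)\cdot e'_H=O(\eps|\alpha|\kappa).
$$
Also $e(\nu)\cdot e_H=-\eta(\vp)$. By (\ref{first}), $\sum\nu_i\dv_\Sigma X_i=\sum\nu_i\dv X_i+O(\eps)$ and $\dv_\Sigma T=O(1)$. The minimal surface equation $\dv_\Sigma(\nu+\eps^2\alpha T)=0$ therefore becomes
\begin{equation}\label{angle}
\eta(\vp)=\nu_1\dv X_1+\nu_2\dv X_2+O\big(\eps(1+|\alpha|)\kappa\big).
\end{equation}
The error tends to zero in $L^1(\sigma_\eps)$, by the Cauchy--Schwarz inequality and $\eps^2\alpha^2\le\eps|\alpha|$.

Let $\psi(q,\vp)$ be smooth with compact support over $B$. Let $h$ be a smooth function of $|\nu|$ equal to $0$ for $|\nu|\le\frac14$ and to $1$ for $|\nu|\ge\frac12$. By (\ref{angle}), (\ref{dn}) and (\ref{de}),
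$$
\dv_\Sigma(h\psi\,\eta)=h\,|\nu|\,V\psi+O\big(|\dd_\vp\psi|\,\eps(1+|\alpha|)\kappa\big)+O\big(|\psi|(|\alpha|+\kappa)\big).
$$
The left-hand side has zero integral. Let $\tilde\mu$ be a limit of the images of $h|\nu|\sigma_\eps$ under $q\mapsto(q,\vp)$. Since $|\nu|\to1$ in measure, $\tilde\mu$ projects to $\sigma_0$ in $B$. Passing to the limit, we obtain
$$
\Big|\int V\psi\,d\tilde\mu\Big|\le C\sup|\psi| .
$$
Thus the divergence of $V\tilde\mu$ is a measure. By (B), applied in local coordinates, $\tilde\mu$-almost every point is an interior point of an integral arc of $V$ contained in $\spt\tilde\mu$. The projection of this arc is a horizontal geodesic contained in $\Sigma$. $\square$

\end{document}
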